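# Every Nontrivial Private Inner Product Protocol Implies Oblivious Transfer

Claude

*Autonomous unpublished manuscript*

## Abstract

Two parties can estimate the inner product of their $n$-bit inputs to within $O(\sqrt n)$ under differential privacy, with no cryptographic assumption. With oblivious transfer and computational privacy, the error drops to $O(1)$. Haitner, Mazor, Silbak, Tsfadia and Yan showed that error $O(n^{1/6})$ requires oblivious transfer, and left the range between $n^{1/6}$ and $\sqrt n$ open. We close this gap. Any $(\varepsilon,\delta)$-computationally private protocol that achieves error $c\,e^{-\varepsilon}\sqrt n\ge 1$ with constant probability on uniform inputs implies oblivious transfer, where $c>0$ is a constant and $\delta$ may be as large as $c$. For uniform inputs this threshold is optimal in both $n$ and $\varepsilon$, up to a constant factor. The proof adapts a technique from manipulation attacks on local differential privacy: amplify privacy with a random subset chosen independently of the protocol, then reduce to randomized response.

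## 1 Introduction

Suppose that two organizations hold different attributes of the same $n$ people and want to know how the attributes are correlated. Alice has $x\in\{\pm1\}^n$, Bob has $y\in\{\pm1\}^n$, and the goal is to estimate $\langle x,y\rangle$. Each party's view must be differentially private [DMNS06] with respect to the other's input.

A trusted curator could answer with constant error. Without one, the error is of order $\sqrt n$ if privacy must hold against unbounded parties [MMPRTV10, HMST22]. If privacy need only hold against efficient parties, the curator can be emulated using *oblivious transfer* (OT) [BNO08, MPRV09].

OT suffices for all of secure computation, so one may hope that a modest gain in accuracy needs less. Haitner, Mazor, Silbak and Tsfadia [HMST22] showed that beating $\sqrt n$ requires key agreement, which does not imply OT in a black-box way [GKMRV00]. Together with Yan [HMSTY25], they showed that error $O(n^{1/6})$ requires OT, and asked what happens in between. We answer their question:

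> *Beating the error that is achievable without cryptography by a large constant factor already requires oblivious transfer.*

**Why Does Accuracy Yield Oblivious Transfer?** A channel whose noise is unknown to both parties gives OT [CK88]. A private protocol hides something from each party, but we do not control what it hides. When $\varepsilon$ is large, it may hide very little.

Cheu, Smith and Ullman [CSU19] met a similar difficulty when attacking arbitrary local protocols, and handled it in two steps. First, they draw a random subset $H$ of the domain, independently of the protocol. Membership in $H$ is then far more private than the input itself. Second, they replace the resulting private bit by randomized response, using a lemma of Kairouz, Oh and Viswanath [KOV15].

We take the same two steps, with a party's entire view in place of a local randomizer. Both steps need new proofs, because computational privacy gives no bound on the probability of an individual view.

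### 1.1 A Representative Example: Constant Privacy

Let $\Pi$ be a protocol with constant $\varepsilon$ that gives Bob an estimate $z$ with error $o(\sqrt n)$.

**The Baseline Reduction.** In [HMSTY25], Bob reveals part of $y$ after secretly deciding whether to resample $k$ entries. Resampling acts as an erasure if $\sqrt k$ exceeds the error, and Alice must not detect it. This approach appears to stall at error $n^{1/4}$. The protocol $\Pi$ may give Alice a randomized response of $y$, and a correlation test then detects any $k\gg\sqrt n$.

**Our Reduction.** Our parties always manipulate their entries, and hide only the locations. They run $\Pi$ on uniform inputs. Then each publishes its input with a secret random subset of density $\sigma$ negated.

The inner product now splits into a part known to Alice, a part known to Bob, and a remainder of order $\sigma\sqrt n$ that depends on both subsets. Using $z$, the parties obtain numbers $u$ and $v$ that differ by this remainder plus the error of $\Pi$. Our main lemma shows that when $\sigma e^{\varepsilon}$ is small, the remainder looks like fresh Gaussian noise to each party, in the sense of characteristic functions.

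We round $u$ and $v$ to bits whose correlation is of order $\lambda$ and whose product is $O(\lambda)$-private, for a small constant $\lambda$. About $1/\lambda$ repetitions make the correlation useful. Comparison with randomized response shows that these repetitions leak only $O(\sqrt\lambda)$ in total, which gives a weak form of OT.

### 1.2 Summary of Results

**Theorem 1.1 (Informal).** For every $\beta>0$ there is $c>0$ with the following property. If an $(\varepsilon,c)$-computationally private protocol estimates the inner product of uniform inputs to within $\ell$ with probability $\beta$, where $1\le \ell\le c\,e^{-\varepsilon}\sqrt n$, then OT exists.

Only one party needs to learn the estimate, and $\varepsilon$ may grow with $n$. Table 1 compares the theorem with earlier work and with a matching protocol.

| Result | Error | Confidence | $\delta$ | Primitive required |
|---|---|---|---|---|
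| [HMST22] | $o_\varepsilon(\sqrt n)$ | constant, or lower | $1/\mathrm{poly}(n)$ | key agreement |
| [HMSTY25] | $n^{1/6}/(Ce^{C\varepsilon})$ | $0.999$ | $1/(3n)$ | OT |
| Theorem 4.3 | $c\,e^{-\varepsilon}\sqrt n$ | any constant | small constant | OT |
| Theorem 5.1 | $O(e^{-\varepsilon}\sqrt n+1)$ | any constant below $1$ | $0$ | none |

*Table 1: The cryptographic cost of estimating the inner product of uniform inputs.*

**Applications.** We classify all two-party counting queries $\sum_k g(x_k,y_k)$ over finite record sets. Either $g$ is additive and constant error needs no assumption, or error $o(\sqrt n)$ requires OT (Corollary 4.5). We also show that a protocol just below the threshold implies one with constant error (Corollary 4.4).

We use the standard definitions with non-uniform adversaries, and we assume constant confidence. The reduction of [HMSTY25] also covers uniform adversaries, and the key agreement result of [HMST22] also covers vanishing confidence. We do not treat those variants.

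### 1.3 Related Work

The closest work is [HMSTY25]. From it and from [HMST22] we take the plan of running $\Pi$ on random inputs and then partly revealing them. The idea of adding secret noise to the revealed entries comes from [HMSTY25]. So does the idea of predicting $y_k$ from an adversary's dependence on the $k$-th coordinate of a random subset.

For the Boolean XOR function, Goyal et al. [GKMPS16] and Haitner, Mazor, Shaltiel and Silbak [HMSS19] showed that sufficiently accurate private protocols imply OT. The principle that correlation much larger than the square of the leakage suffices is due to [HMSS19]. Section 3 gives a self-contained proof of the case we need. Our main contribution is Section 4, which obtains such bits from inner product.

The proof of the main lemma uses Tikhomirov's characteristic-function version of Stein's method [Tik80]. Our use of sparse subsets is related to privacy amplification by subsampling [KLNRS08].

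### 1.4 Organization

Section 2 gives the definitions. Section 3 builds OT from private bits, and Section 4 builds those bits from an inner product protocol. Section 5 gives the matching protocol. Appendix A proves the main lemma.

## 2 Threat Model and Preliminaries

### 2.1 Computational Differential Privacy

Protocols run in time polynomial in a security parameter $\kappa$. The input length $n=n(\kappa)$ and the error bound $\ell=\ell(\kappa)$ are polynomially bounded and efficiently computable. The parameters $\varepsilon,\delta\ge0$ may also depend on $\kappa$.

A party's *view* consists of its input, its coins and the messages. We write $V_A(x,y)$ and $V_B(x,y)$ for the two views.

**Definition 2.1 ([BNO08, MPRV09]).** A protocol is *$(\varepsilon,\delta)$-computationally differentially private* (CDP) if the following holds for every polynomial-size family of Boolean circuits $D$ and all large $\kappa$. For all $x$, and all $y,y'$ that differ in one entry,
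$$\Pr[D(V_A(x,y))=1]\le e^\varepsilon\Pr[D(V_A(x,y'))=1]+\delta .$$
The same must hold with the parties exchanged.

A protocol is *$(\ell,\beta)$-accurate* if Bob's output $z$ satisfies $\Pr[|z-\langle x,y\rangle|\le\ell]\ge\beta$ for all large $\kappa$, where $x,y\in\{\pm1\}^n$ are independent and uniform. We write $\mathrm{err}=z-\langle x,y\rangle$.

### 2.2 Threat Model: Weak Oblivious Transfer

Parties are semi-honest: they follow the protocol and then apply a polynomial-size circuit to their view.

**Definition 2.2.** A *$\nu$-weak OT* is a protocol without inputs in which Alice outputs $o_0,o_1\in\{\pm1\}$ and Bob outputs $C\in\{0,1\}$ and $o\in\{\pm1\}$. For every polynomial-size predictor and all large $\kappa$:

1. $\Pr[o\ne o_C]\le\nu$.
2. The predictor guesses $C$ from Alice's view with probability at most $\frac12+\nu$.
3. The predictor guesses $o_{1-C}$ from Bob's view with probability at most $\frac12+\nu$.

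The following is the only cryptographic result on which our main theorem relies.

**Theorem 2.3 (Wullschleger [Wul07], building on [DKS99]).** There is an absolute constant $\nu_0\in(0,1)$ such that a $\nu_0$-weak OT implies a computationally secure semi-honest OT protocol.

The definition in [Wul07] also gives the predictor the bit $\mathbf 1[o\ne o_C]$. This changes its success probability by at most $\nu$, so it affects only the value of $\nu_0$.

### 2.3 Notational Conventions

A *test* is a family of polynomially bounded complex-valued functions $D_\kappa$ on strings of polynomial length, with the following property. For every polynomial $P$, some polynomial-size circuit family approximates $D_\kappa$ pointwise to within $1/P(\kappa)$.

Tests are closed under sums, products, clipping and fixing inputs. They are also closed under averaging: if $D(v,w)$ is a test, then so is $\mathbb E_w D(v,w)$, for any distribution of $w$. Indeed, by Hoeffding's inequality and a union bound over $v$, a fixed list of polynomially many samples approximates the average for every $v$. That list can be hard-wired.

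Hard-wired values can be chosen in the worst way for each $\kappa$. Our asymptotic estimates are therefore uniform over them.

We describe protocols using real arithmetic. Rounding to polynomially many bits changes their distributions negligibly. We omit from views the coins used to draw a biased bit, since they can be resampled from the bias and the outcome. We write $i=\sqrt{-1}$ and $\|G\|=(\mathbb E|G|^2)^{1/2}$, and $\mathrm{negl}$ denotes a negligible function of $\kappa$.

## 3 Oblivious Transfer from Protocols for a Single Bit

**Definition 3.1.** A *bit protocol* has no inputs and gives Alice $a\in\{\pm1\}$ and Bob $b\in\{\pm1\}$. Each party's view includes its output. Let $s=ab$.

- The protocol is *$\alpha$-correlated* if $\mathbb E s\ge\alpha$ for all large $\kappa$.
- It is *$(\lambda,\gamma)$-private* if every $[0,1]$-valued test $D$ of either party's view satisfies $|\mathbb E[Ds]|\le\lambda\,\mathbb E D+\gamma$ for all large $\kappa$.

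We first show that independent runs of a private bit protocol leak little more than randomized response. We then use this to construct weak OT.

### 3.1 Reduction to Randomized Response

Any statistically private randomizer for one bit is a post-processing of randomized response [KOV15]. In the computational setting the same formula produces signed measures. We show that tests cannot exploit their negative parts.

Write $\mathbf V(D)$ for the integral of $D$ against a measure $\mathbf V$.

**Lemma 3.2.** Fix constants $\varepsilon',\delta'>0$ and $M\in\mathbb N$, and let $\mu=\tanh(\varepsilon'/2)$. Let $\mathbf V^+,\mathbf V^-$ be families of distributions such that
$$\mathbf V^{\pm}(D)\le e^{\varepsilon'}\mathbf V^{\mp}(D)+\delta'$$
for every $[0,1]$-valued test $D$ and all large $\kappa$. For $\vec s\in\{\pm1\}^M$, let $\mathbf V^{\vec s}=\bigotimes_j\mathbf V^{s_j}$. Then for every $[0,1]$-valued test $D$ on $M$-tuples, all large $\kappa$, and all $\vec s,\vec s\,'$,
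$$|\mathbf V^{\vec s}(D)-\mathbf V^{\vec s\,'}(D)|\le \frac{\varepsilon'\sqrt M}{2}+\frac{2M\delta'}{\mu^M}.$$

*Proof.* Define
$$\mathbf Q^\pm=\frac{(1+\mu)\mathbf V^\pm-(1-\mu)\mathbf V^\mp}{2\mu},\qquad\text{so that}\qquad \mathbf V^\pm=\frac{1+\mu}{2}\mathbf Q^\pm+\frac{1-\mu}{2}\mathbf Q^\mp .$$
Each $\mathbf Q^\pm$ has total mass $1$ and $\ell_1$ norm at most $1/\mu$. We have $e^{\varepsilon'}=(1+\mu)/(1-\mu)$. Applying the hypothesis to $D$ and to $1-D$ therefore gives
$$-\delta'/\mu\le\mathbf Q^\pm(D)\le1+\delta'/\mu. \tag{1}$$

We claim that $(\mathbf Q^{w_1}\otimes\dots\otimes\mathbf Q^{w_j})(D)$ lies within $j\delta'/\mu^j$ of $[0,1]$, for all signs $w_1,\dots,w_j$, every $[0,1]$-valued test $D$ on $j$-tuples, and all large $\kappa$. The case $j=1$ is (1).

For larger $j$, integrate out the last argument. This gives a test on $(j-1)$-tuples. By (1) with the other arguments hard-wired, all its values lie within $\delta'/\mu$ of $[0,1]$. Clipping it to $[0,1]$ changes the remaining integral by at most $(\delta'/\mu)\mu^{-(j-1)}$. The inductive hypothesis applies to the clipped test, which proves the claim.

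Now let $\vec w$ be the $\varepsilon'$-randomized response of $\vec s$, so that $w_j=s_j$ with probability $(1+\mu)/2$, independently for each $j$. Then $\mathbf V^{\vec s}(D)=\mathbb E_{\vec w}[(\bigotimes_j\mathbf Q^{w_j})(D)]$. The randomized responses of $\vec s$ and $\vec s\,'$ have KL divergence at most $M\mu\varepsilon'\le M\varepsilon'^2/2$. By Pinsker's inequality, their statistical distance is at most $\varepsilon'\sqrt M/2$. Combining this with the claim for $j=M$ gives the bound. ∎

### 3.2 The Transfer Protocol

**Theorem 3.3.** For every $\beta_0\in(0,1]$ there are constants $\lambda\in(0,1/10]$ and $\gamma\in(0,\beta_0\lambda]$ such that any $\beta_0\lambda$-correlated, $(\lambda,\gamma)$-private bit protocol implies OT.

*Proof.* Let $m$ be the least even integer that is at least $\ln(2/\nu_0)/(2\beta_0\lambda)$. Since $\lambda\sqrt m\to0$ as $\lambda\to0$, we can fix $\lambda\le 1/10$ with $5\lambda\sqrt m\le\nu_0/2$. Let $\mu=\tanh(7\lambda/2)$, and fix $\gamma\in(0,\beta_0\lambda]$ with $12m\gamma/\mu^{2m}\le\nu_0/2$.

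Let $\alpha=\mathbb E s$ and $\pi_\pm=(1\pm\alpha)/2$. Correlation, and privacy for the test $D=1$, give $\beta_0\lambda\le\alpha\le2\lambda$. Let $\mathbf V^\pm$ be the law of one party's view given $s=\pm1$. Privacy says that
$$(1-\lambda)\pi_\pm\mathbf V^\pm(D)\le(1+\lambda)\pi_\mp\mathbf V^\mp(D)+\gamma .$$
Since $\lambda\le1/10$, this implies $\mathbf V^\pm(D)\le e^{7\lambda}\mathbf V^\mp(D)+3\gamma$. Lemma 3.2 with $M=2m$ then gives, for either party,
$$|\mathbf V^{\vec s}(D)-\mathbf V^{\vec s\,'}(D)|\le\nu_0\qquad\text{for all }\vec s,\vec s\,'\in\{\pm1\}^{2m}. \tag{2}$$

The parties repeat the following attempt until Bob accepts, at most $\kappa$ times.

> **Protocol 1: one attempt at weak OT.**
>
> 1. Run the bit protocol $2m$ times, obtaining $(a_{p,j},b_{p,j})$ for $p\in\{0,1\}$ and $j\in[m]$.
> 2. Alice draws uniform signs $o_0,o_1$ and sends all the products $o_pa_{p,j}$.
> 3. Bob forms the $2\times m$ array $d_{p,j}=o_pa_{p,j}b_{p,j}=o_ps_{p,j}$. He accepts if one row is constant and the other sums to zero. He announces only whether he accepts.
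> 4. On acceptance, Alice outputs $(o_0,o_1)$. Bob outputs the index $C$ of the constant row and its value $o$.

Acceptance and $C$ depend only on the array $\vec s=(s_{p,j})$. An attempt is accepted with probability at least $0.4^{2m}$, so all attempts fail with negligible probability. Rejected attempts are independent of the accepted one and can be averaged out of any test. It remains to analyze a single attempt conditioned on acceptance.

*Correctness.* Bob errs exactly when the constant row of $\vec s$ is all $-1$. This has probability
$$\frac{\pi_-^m}{\pi_+^m+\pi_-^m}\le e^{-2\alpha m}\le\nu_0/2 .$$

*Security against Alice.* By symmetry $C$ is uniform, and $(o_0,o_1)$ is independent of the $2m$ runs. Given either value of $C$, Alice's views of those runs have a law that is a mixture of the distributions $\mathbf V^{\vec s}$. By (2), she guesses $C$ with probability at most $\frac12+\nu_0/2$.

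*Security against Bob.* Bob's view is determined by $d$ and his views of the runs. Condition on $d$ and $o_C$. Two arrays $\vec s$ remain possible, one for each value of $o_{1-C}$. They differ by negating a balanced row, so they are equally likely. Given $\vec s$, his views of the runs have law $\mathbf V^{\vec s}$. By (2), he guesses $o_{1-C}$ with probability at most $\frac12+\nu_0/2$.

The protocol is thus a $\nu_0$-weak OT, and Theorem 2.3 applies. ∎

## 4 Oblivious Transfer from Protocols for Inner Product

Throughout this section, $\Pi$ is an $(\varepsilon,\delta)$-CDP protocol run on independent uniform inputs $x,y\in\{\pm1\}^n$.

### 4.1 A Family of Random Manipulations

Let $\sigma=\sigma(\kappa)\in(0,1/2]$. Draw sets $H,H'\subseteq[n]$ by including each index in each set with probability $\sigma$. All these choices are independent of each other and of the execution of $\Pi$.

Let $\tilde x$ be $x$ with the entries in $H$ negated, and let $\tilde y$ be $y$ with the entries in $H'$ negated. Define
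$$\rho=1-2\sigma,\qquad\tau=\sqrt{1-\rho^2}=2\sqrt{\sigma(1-\sigma)},\qquad x^\perp=x-\rho\tilde x,\qquad y^\perp=y-\rho\tilde y .$$
The entries of $x^\perp$ and $y^\perp$ are independent, with mean $0$ and variance $\tau^2$. Expanding the inner product gives
$$\langle x,y\rangle=\rho\langle x,\tilde y\rangle+\rho\langle\tilde x,y^\perp\rangle+\langle x^\perp,y^\perp\rangle. \tag{3}$$
Once $\tilde x$ and $\tilde y$ are public, Alice knows the first term and Bob knows the second.

To study the third term, put
$$\xi_k=\frac{\mathbf 1[k\in H]-\sigma}{\sqrt{\sigma(1-\sigma)}},\qquad h_k=\frac{x_ky^\perp_k}{\tau},\qquad W=\frac1{\sqrt n}\sum_{k=1}^n\xi_kh_k .$$
Since $x^\perp_k=x_k(\tau^2+\rho\tau\xi_k)$, we have
$$\langle x^\perp,y^\perp\rangle=\tau^2\langle x,y^\perp\rangle+\rho\tau^2\sqrt n\,W. \tag{4}$$

Thus $W$ is a centered sum of the $h_k$ over the random set $H$. The next lemma says that $W$ looks Gaussian to Alice, even though she knows $H$. It plays the role that the random-subset amplification lemma plays in [CSU19].

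**Lemma 4.1 (Amplification by a random subset).** Fix a constant $t>0$, and let
$$\theta=3\sqrt{\sigma e^\varepsilon}+2\sqrt\delta,\qquad\eta=\frac1{\sigma\sqrt n}.$$
Let $D(V_A,\tilde y,H)$ be a test with $|D|\le1$. Define $\Phi(r)=\mathbb E_H[De^{irW}]$, where the execution of $\Pi$ and the set $H'$ are held fixed. Then for all large $\kappa$,
$$\mathbb E\,\big|\Phi(t)-e^{-t^2/2}\Phi(0)\big|^2\le4(1+t)^3(\theta+\eta).$$
The same holds with the roles of the parties exchanged.

The proof is in Appendix A.

### 4.2 The Reduction

The bit protocol has parameters $t,L>0$ and an integer $J\ge2$, which we choose in Section 4.2.2.

> **Protocol 2: a bit protocol from $\Pi$.**
>
> 1. Alice draws $q\in\{1,\dots,J-1\}$ with probability proportional to $J-q$, and a uniform $\varphi\in\{0,\pi/2\}$. She sends both.
> 2. The parties set $\omega=q/(JL)$, and let $\sigma\in(0,1/10]$ be the solution of $\omega\rho\tau^2\sqrt n=t$.
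> 3. They run $\Pi$ on uniform inputs $x,y$, and Bob obtains $z$.
> 4. Alice draws $H$ and sends $\tilde x$. Bob draws $H'$ and sends $\tilde y$.
> 5. Alice computes $u=\rho\langle x,\tilde y\rangle$. Bob computes $v=z-\rho\langle\tilde x,y^\perp\rangle$.
> 6. Using fresh coins, Alice outputs a sign $a$ with mean $\cos(\omega u+\varphi)$, and Bob outputs a sign $b$ with mean $\cos(\omega v+\varphi)$.

#### 4.2.1 Analysis for a fixed frequency

**Lemma 4.2.** Fix $q$ and let $\lambda=e^{-t^2/2}$. Suppose that $4(1+t)^3(\theta+\eta)\le\gamma^2$ for a constant $\gamma>0$. Then Protocol 2, conditioned on $q$, is $(\lambda,\gamma)$-private. Moreover, for all large $\kappa$,
$$2\,\mathbb E[ab]\ge\lambda\big(\mathbb E\cos(\omega\,\mathrm{err})-t\tau/\rho\big)-\gamma .$$

*Proof.* By (3), $v-u=\mathrm{err}+\langle x^\perp,y^\perp\rangle$. By (4) and the choice of $\sigma$,
$$\omega(v-u)=\psi+tW,\qquad\text{where}\qquad\psi=\omega\,\mathrm{err}+\omega\tau^2\langle x,y^\perp\rangle .$$
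The phase $\psi$ does not depend on $H$. For any test $D^*(V_A,\tilde y,H)$ with $|D^*|\le1$, we average over $H$ first and apply Lemma 4.1. This gives
$$\big|\mathbb E[D^*e^{i\omega(v-u)}]-\lambda\,\mathbb E[D^*e^{i\psi}]\big|\le\gamma. \tag{5}$$
In particular,
$$\big|\mathbb E[D^*e^{i\omega(v-u)}]\big|\le\lambda\,\mathbb E|D^*|+\gamma. \tag{6}$$
The quantity $\langle x^\perp,y^\perp\rangle$ is symmetric in the parties, and $\mathrm{err}$ depends on neither subset. Hence (6) also holds for tests $D^*(V_B,\tilde x,H')$.

*Privacy.* Let $D$ be a $[0,1]$-valued test of Alice's view in Protocol 2. Averaging over Bob's last coins gives
$$\mathbb E[Dab]=\operatorname{Re}\mathbb E\big[Da\,e^{i(\omega u+\varphi)}\,e^{i\omega(v-u)}\big].$$
Let $D^*$ be the average of $Da\,e^{i(\omega u+\varphi)}$ over $\varphi$ and $a$. It is a test of $(V_A,\tilde y,H)$, with $|D^*|\le1$ and $\mathbb E|D^*|\le\mathbb ED$. So (6) gives $|\mathbb E[Dab]|\le\lambda\,\mathbb ED+\gamma$.

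For a test of Bob's view, we have in the same way
$$\mathbb E[Dab]=\operatorname{Re}\mathbb E\big[Db\,e^{-i(\omega v+\varphi)}\,e^{i\omega(v-u)}\big].$$
Bob computes $v$ from $(V_B,\tilde x,H')$, so the same argument applies.

*Correlation.* Averaging over $\varphi$ gives $2\,\mathbb E[ab]=\mathbb E\cos(\omega(v-u))$. By (5) with $D^*=1$, this is at least $\lambda\,\mathbb E\cos\psi-\gamma$. Finally, $\|\langle x,y^\perp\rangle\|=\tau\sqrt n$, so
$$\mathbb E|\psi-\omega\,\mathrm{err}|\le\omega\tau^3\sqrt n=t\tau/\rho .$$
The bound follows because cosine is $1$-Lipschitz. ∎

#### 4.2.2 Analysis for a random frequency

At a fixed frequency, inaccurate executions could cancel the correlation produced by accurate ones. The distribution of $q$ is chosen to prevent this.

**Theorem 4.3.** For every $\beta\in(0,1]$ there is $c>0$ with the following property. Suppose that an $(\varepsilon,\delta)$-CDP protocol is $(\ell,\beta)$-accurate, and that for all large $\kappa$,
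$$\delta\le c\qquad\text{and}\qquad1\le\ell\le c\,e^{-\varepsilon}\sqrt n .$$
Then OT exists.

*Proof.* Take $\lambda$ and $\gamma$ from Theorem 3.3 with $\beta_0=\beta/16$. Set
$$t=\sqrt{2\ln(1/\lambda)},\qquad J=\lceil4/\beta\rceil,\qquad L=\ell/\sqrt c,$$
where $c\in(0,1)$ is chosen below. Then $c^{-1/2}\le L\le\sqrt c\,e^{-\varepsilon}\sqrt n$.

*The choice of $c$.* Step 2 of Protocol 2 asks for a solution of
$$4\sigma(1-\sigma)(1-2\sigma)=\frac{tJL}{q\sqrt n}.$$
On $[0,1/10]$, the left side is increasing and lies between $2\sigma$ and $4\sigma$. The right side lies between $tL/\sqrt n$ and $tJ\sqrt c\,e^{-\varepsilon}$. For small $c$ there is therefore a unique solution, and it satisfies
$$\sigma e^\varepsilon\le tJ\sqrt c/2,\qquad\eta\le4\sqrt c/t .$$
Together with $\delta\le c$, this shows that $\theta$, $\eta$ and $\tau/\rho$ tend to $0$ with $c$, uniformly in $q,n,\ell$ and $\varepsilon$. Fix $c$, depending only on $\beta$, so that
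$$4(1+t)^3(\theta+\eta)\le\gamma^2\qquad\text{and}\qquad t\tau/\rho\le\beta/16 .$$

*Privacy.* Lemma 4.2 applies to each of the finitely many values of $q$. Averaging over $q$ shows that Protocol 2 is $(\lambda,\gamma)$-private.

*Correlation.* The Fejér kernel
$$F(w)=1+2\sum_{q=1}^{J-1}\Big(1-\frac qJ\Big)\cos(qw)=\frac1J\Big|\sum_{j=0}^{J-1}e^{ijw}\Big|^2$$
is nonnegative. It is at least $J/2$ when $|w|\le1/J$, since each cosine is then at least $1/2$. Take $w=\mathrm{err}/(JL)$. Accuracy and $L\ge\ell$ give $\mathbb EF(w)\ge\beta J/2$.

The weights $2(1-q/J)$ sum to $J-1$ and are proportional to the probabilities in Step 1. Hence
$$\mathbb E_q\,\mathbb E\cos(\omega\,\mathrm{err})=\frac{\mathbb EF(w)-1}{J-1}\ge\frac{\beta J/2-1}{J-1}\ge\frac\beta4 .$$
By Lemma 4.2 and $\gamma\le\beta\lambda/16$,
$$\mathbb E[ab]\ge\frac\lambda2\Big(\frac\beta4-\frac\beta{16}-\frac\beta{16}\Big)=\beta_0\lambda .$$
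Protocol 2 thus satisfies both hypotheses of Theorem 3.3, and OT exists. ∎

### 4.3 Applications to Accuracy and Counting Queries

Given OT, the parties can securely evaluate a noisy count [GMW87]. For every constant $\varepsilon'>0$, this gives an $(\varepsilon',\mathrm{negl})$-CDP protocol with expected error $O(1/\varepsilon')$ on every input [BNO08, MPRV09]. Theorem 4.3 therefore has the following consequence.

**Corollary 4.4.** Under the hypotheses of Theorem 4.3, for every constant $\varepsilon'>0$ there is an $(\varepsilon',\mathrm{negl})$-CDP inner product protocol with expected error $O(1/\varepsilon')$ on every input.

Next, fix finite sets $\mathcal X,\mathcal Y$ and a function $g:\mathcal X\times\mathcal Y\to\mathbb Z$. Call $g$ *additive* if $g(x,y)=g_1(x)+g_2(y)$ for some $g_1,g_2$.

Let $N$ be an integer random variable with $\Pr[N=j]\propto e^{-|j|/2}$. Adding $N$ to an integer statistic of sensitivity $2$ is $1$-differentially private. We also have $\Pr[N=0]\ge1/5$ and $\|N\|\le3$.

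**Corollary 4.5.** Fix constants $\varepsilon,\beta>0$, let $n\to\infty$ with $\kappa$, and consider the query $\sum_kg(x_k,y_k)$.

1. If $g$ is additive, an $\varepsilon$-private protocol achieves expected error $O_g(1/\varepsilon)$ with no assumption.
2. Otherwise, any $(\varepsilon,o(1))$-CDP protocol that has error at most $\ell=o(\sqrt n)$ with probability at least $\beta$ on every input implies OT.

*Proof.* In the first case, Alice sends $\sum_kg_1(x_k)$ with Laplace noise, and Bob adds his own sum.

In the second case, some $2\times2$ submatrix of $g$ is not additive. Label its rows and columns by $\pm1$. On this submatrix, $g(x,y)=c_0+c_1x+c_2y+c_3xy$ with $c_3\ne0$.

The parties run the given protocol on these records, and Alice also sends $N+\sum_kx_k$. The combination is $(\varepsilon+1,o(1))$-CDP. Bob subtracts the constant and linear terms from his estimate and divides by $c_3$. With probability at least $\beta/5$, the estimate is accurate and $N=0$. He then has $\langle x,y\rangle$ to within $\ell/|c_3|$, so Theorem 4.3 applies. ∎

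## 5 A Protocol with Optimal Accuracy Without Cryptography

The decomposition (3) also shows that the threshold in Theorem 4.3 is the right one. The reduction uses a density $\sigma$ well below $e^{-\varepsilon}$. At a density of order $e^{-\varepsilon}$, publishing $\tilde x$ and $\tilde y$ is itself private.

**Theorem 5.1.** For every $\varepsilon\ge0$, there is a protocol that is $\varepsilon$-private against unbounded parties and satisfies $\|\mathrm{err}\|\le4e^{1-\varepsilon}\sqrt n+3$ on uniform inputs.

*Proof.* If $\varepsilon<1$, Bob outputs $0$, and $\|\mathrm{err}\|=\sqrt n$.

Otherwise, let $\sigma=1/(1+e^{\varepsilon-1})$. The parties exchange $\tilde x$ and $\tilde y$, which is $(\varepsilon-1)$-randomized response. Alice then sends $\langle x,\tilde y\rangle+N$, at an additional privacy cost of $1$. Bob outputs
$$z=\rho\big(\langle x,\tilde y\rangle+N\big)+\rho\langle\tilde x,y^\perp\rangle .$$
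By (3), $\mathrm{err}=\rho N-\langle x^\perp,y^\perp\rangle$. Hence $\|\mathrm{err}\|\le3+\tau^2\sqrt n$, and $\tau^2\le4\sigma\le4e^{1-\varepsilon}$. ∎

By Chebyshev's inequality, this protocol has error $O(e^{-\varepsilon}\sqrt n+1)$ with any fixed confidence below $1$.

## References

- [BNO08] A. Beimel, K. Nissim, E. Omri. Distributed private data analysis: simultaneously solving how and what. CRYPTO 2008.
- [CK88] C. Crépeau, J. Kilian. Achieving oblivious transfer using weakened security assumptions. FOCS 1988.
- [CSU19] A. Cheu, A. Smith, J. Ullman. Manipulation attacks in local differential privacy. arXiv:1909.09630, 2019.
- [DKS99] I. Damgård, J. Kilian, L. Salvail. On the (im)possibility of basing oblivious transfer and bit commitment on weakened security assumptions. EUROCRYPT 1999.
- [DMNS06] C. Dwork, F. McSherry, K. Nissim, A. Smith. Calibrating noise to sensitivity in private data analysis. TCC 2006.
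- [GKMPS16] V. Goyal, D. Khurana, I. Mironov, O. Pandey, A. Sahai. Do distributed differentially-private protocols require oblivious transfer? ICALP 2016.
- [GKMRV00] Y. Gertner, S. Kannan, T. Malkin, O. Reingold, M. Viswanathan. The relationship between public key encryption and oblivious transfer. FOCS 2000.
- [GMW87] O. Goldreich, S. Micali, A. Wigderson. How to play any mental game. STOC 1987.
- [HMSS19] I. Haitner, N. Mazor, R. Shaltiel, J. Silbak. Channels of small log-ratio leakage and characterization of two-party differentially private computation. TCC 2019.
- [HMST22] I. Haitner, N. Mazor, J. Silbak, E. Tsfadia. On the complexity of two-party differential privacy. STOC 2022. arXiv:2108.07664.
- [HMSTY25] I. Haitner, N. Mazor, J. Silbak, E. Tsfadia, C. Yan. Mildly accurate computationally differentially private inner product protocols imply oblivious transfer. arXiv:2502.15629, 2025.
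- [KLNRS08] S. Kasiviswanathan, H. Lee, K. Nissim, S. Raskhodnikova, A. Smith. What can we learn privately? FOCS 2008.
- [KOV15] P. Kairouz, S. Oh, P. Viswanath. The composition theorem for differential privacy. ICML 2015.
- [MMPRTV10] A. McGregor, I. Mironov, T. Pitassi, O. Reingold, K. Talwar, S. Vadhan. The limits of two-party differential privacy. FOCS 2010. Corrected version: ECCC TR11-106.
- [MPRV09] I. Mironov, O. Pandey, O. Reingold, S. Vadhan. Computational differential privacy. CRYPTO 2009.
- [Tik80] A. N. Tikhomirov. On the convergence rate in the central limit theorem for weakly dependent random variables. Theory of Probability and its Applications 25, 1980.
- [Wul07] J. Wullschleger. Oblivious-transfer amplification. EUROCRYPT 2007.

## A Proofs for Section 4

We keep the notation of Section 4.1. The variables $\xi_1,\dots,\xi_n,h_1,\dots,h_n$ are independent. Each has mean $0$, variance $1$, and absolute value at most $\sigma^{-1/2}$.

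Lemma 4.1 is trivial if $\theta\ge1$ or $\eta\ge1$, because its left side is at most $4$. We therefore assume $\theta,\eta<1$. In particular $1/\sigma\le\sqrt n$, so all the quantities below are polynomially bounded.

### A.1 A bound for one coordinate

The next claim is the only place where the proof of Theorem 4.3 uses the privacy of $\Pi$. Write $y_{-k}$ for $y$ without its $k$-th entry.

**Claim A.1.** For every $k$ and every test $G(V_A,y_{-k},\tilde y)$,
$$|\mathbb E[Gh_k]|\le\theta\|G\|+\mathrm{negl}.$$

*Proof.* First suppose that $G$ is computed exactly by polynomial-size circuits. Condition on $(x,y_{-k},\tilde y)$. Since $y$ is uniform, there are two cases.

- With probability $1-\sigma$, we have $y_k=\tilde y_k$ and $h_k=x_k\tilde y_k\sqrt{\sigma/(1-\sigma)}$. Let $\mathbf P$ be the law of $V_A$ in this case.
- With probability $\sigma$, we have $y_k=-\tilde y_k$ and $h_k=-x_k\tilde y_k\sqrt{(1-\sigma)/\sigma}$. Let $\mathbf P'$ be the law of $V_A$ in this case.

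The conditional expectation of $Gh_k$ therefore has absolute value at most
$$\sqrt{\sigma(1-\sigma)}\,\big(\mathbb E_{\mathbf P}|G|+\mathbb E_{\mathbf P'}|G|\big). \tag{7}$$

For $w>0$, let $p(w)=\mathbf P(|G|>w)$ and $p'(w)=\mathbf P'(|G|>w)$. The event $|G|>w$ is decided by a polynomial-size circuit, and the two laws come from neighboring inputs. So $p'(w)\le e^\varepsilon p(w)+\delta$, for all large $\kappa$ and uniformly over $w$ and the conditioning. Considering the cases $p'(w)\le\delta$ and $p'(w)>\delta$ separately, we obtain
$$p'(w)\le\min\{1,e^\varepsilon p(w)\}+\min\{\delta,p'(w)\}.$$

Let $\|G\|_{\mathbf P}$ and $\|G\|_{\mathbf P'}$ be the $L_2$ norms under the two laws. Bound both tails on the right by Chebyshev's inequality, and integrate using $\int_0^\infty\min\{A,B/w^2\}\,dw=2\sqrt{AB}$. This gives
$$\mathbb E_{\mathbf P'}|G|\le2e^{\varepsilon/2}\|G\|_{\mathbf P}+2\sqrt\delta\,\|G\|_{\mathbf P'} .$$
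Hence (7) is at most
$$3\sqrt{\sigma e^\varepsilon}\cdot\sqrt{1-\sigma}\,\|G\|_{\mathbf P}+2\sqrt\delta\cdot\sqrt\sigma\,\|G\|_{\mathbf P'}\le\theta\sqrt{(1-\sigma)\|G\|_{\mathbf P}^2+\sigma\|G\|_{\mathbf P'}^2}.$$
The last square root is the conditional $L_2$ norm of $G$. Removing the conditioning with Jensen's inequality gives $|\mathbb E[Gh_k]|\le\theta\|G\|$.

For a general test, apply this bound to a circuit that approximates $G$ to within $1/P(\kappa)$. Since $\mathbb E|h_k|\le1$ and $\theta<1$, the loss is at most $2/P(\kappa)$. This holds for every polynomial $P$, so the loss is negligible. ∎

### A.2 A bound for the random subset

*Proof of Lemma 4.1.* Let $X_k=\xi_kh_k/\sqrt n$ and $W_k=W-X_k$. The $X_k$ are independent, with $\mathbb EX_k^2=1/n$ and $|X_k|\le\eta$. It follows that
$$\mathbb E\Big|1-\sum_kX_k^2\Big|\le\eta,\qquad\sum_k\mathbb E|X_k|^3\le\eta. \tag{8}$$
For $r\in[0,t]$, define
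$$g_k(r)=\mathbb E_H\big[D\,\xi_k\,e^{irW_k}\big],\qquad S(r)=\frac1{\sqrt n}\sum_kh_k\,g_k(r).$$
The sum $W_k$ does not involve $y_k$, and $V_A$ contains $x$. Thus $g_k(r)$ is a test of $(V_A,y_{-k},\tilde y)$.

*Step 1: the coefficients $g_k$ are small.* Fix the execution and $H'$. The functions $\xi_k$ are orthonormal with respect to the law of $H$, so Bessel's inequality gives
$$\sum_k\big|\mathbb E_H[D\,\xi_k\,e^{irW}]\big|^2\le1 .$$
Replacing $W$ by $W_k$ changes the $k$-th coefficient by at most $r\,\mathbb E_H|\xi_kX_k|=r|h_k|/\sqrt n$. By the triangle inequality, $(\sum_k\|g_k(r)\|^2)^{1/2}\le1+r$. Cauchy–Schwarz then gives
$$\sum_k\|g_k(r)\|\le(1+t)\sqrt n. \tag{9}$$

*Step 2: a differential equation for $\Phi$.* We have $\Phi'(r)=i\sum_k\mathbb E_H[DX_ke^{irW}]$. Taylor expansion of $1-e^{-irX_k}$ gives
$$e^{irW}=e^{irW_k}+e^{irW}(irX_k+R_k),\qquad|R_k|\le r^2X_k^2/2 .$$
Substituting this into the $k$-th term yields
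$$\Phi'(r)+r\Phi(r)=iS(r)+R(r), \tag{10}$$
where
$$R(r)=r\,\mathbb E_H\Big[De^{irW}\Big(1-\sum_kX_k^2\Big)\Big]+i\sum_k\mathbb E_H\big[De^{irW}X_kR_k\big].$$
By (8), $\mathbb E|R(r)|\le(r+r^2/2)\eta\le(1+t)^2\eta$.

Let $\Delta=\Phi(t)-e^{-t^2/2}\Phi(0)$, so that $|\Delta|\le2$. Multiplying (10) by $e^{(r^2-t^2)/2}$ and integrating gives
$$\Delta=\int_0^te^{(r^2-t^2)/2}\big(iS(r)+R(r)\big)\,dr .$$
We multiply by $\overline\Delta$ and take expectations, obtaining
$$\mathbb E|\Delta|^2\le t\,\sup_{0\le r\le t}\big|\mathbb E[\overline\Delta\,S(r)]\big|+2t(1+t)^2\eta. \tag{11}$$

*Step 3: applying privacy.* Define $\Delta_k=\mathbb E_H[De^{itW_k}]-e^{-t^2/2}\Phi(0)$. This is a test of $(V_A,y_{-k},\tilde y)$, and
$$|\Delta_k|\le2,\qquad|\Delta-\Delta_k|\le t|h_k|/\sqrt n .$$
Apply Claim A.1 to $G=\overline{\Delta_k}\,g_k(r)$, and use $\|h_k^2\|\le\sigma^{-1/2}$ to bound the difference between $\Delta$ and $\Delta_k$. Uniformly in $k$ and $r$,
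$$\big|\mathbb E[\overline\Delta\,g_k(r)\,h_k]\big|\le2\theta\|g_k(r)\|+\frac t{\sqrt n}\,\mathbb E\big[|g_k(r)|\,h_k^2\big]+\mathrm{negl}\le\Big(2\theta+\frac t{\sqrt{\sigma n}}\Big)\|g_k(r)\|+\mathrm{negl}.$$
Sum over $k$ and divide by $\sqrt n$. By (9) and $1/\sqrt{\sigma n}\le\eta$,
$$\big|\mathbb E[\overline\Delta\,S(r)]\big|\le(1+t)(2\theta+t\eta)+\mathrm{negl}.$$

Inserting this in (11) gives $\mathbb E|\Delta|^2\le3(1+t)^3(\theta+\eta)+\mathrm{negl}$. Since $\eta\ge1/\sqrt n$, the negligible term is at most $\eta$ for large $\kappa$, which proves the stated bound.

The argument used only the uniformity of the inputs and Definition 2.1. Both are symmetric in the parties, so the bound also holds with their roles exchanged. ∎
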